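\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\EE}{\mathcal E}
\newcommand{\kk}{\boldsymbol\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Global Existence for the Motion by Curvature\\ of Networks in Arbitrary Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that every finite network of curves in $\R^n$ can be moved by curvature for all times, with a closed countable set of singular times. No assumption is made on the topology, the initial angles, embeddedness or the multiplicity of blow-up limits. Between singular times the curves meet in triple junctions at $120$ degrees, possibly with edges of length zero. Such edges can be avoided if finitely many multiple junctions are allowed to split. For trees the singular times are bounded and the flow converges to a Steiner network. The main tool is an $\eps$-regularity theorem which holds with any multiplicity and excludes changes of topology.
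\end{abstract}

\section{Introduction}

A submanifold moves by mean curvature when it follows the negative gradient of the area. For closed embedded curves in the plane the whole evolution is known~\cite{GH,Gr}. Immersed planar curves may form cusps and can be continued past them~\cite{AG}. The next case is that of \emph{networks} of curves joined at triple junctions, which model grain boundaries. Here edges and loops shrink and junctions collide, so that a global theory has to pass through changes of topology.

The short time theory goes back to Bronsard and Reitich~\cite{BR} and to Mantegazza, Novaga and Tortorelli~\cite{MNT}. G\"o{\ss}wein, Menzel and Pluda~\cite{GMP} proved that a regular network in $\R^n$ of class $W^{2-2/p}_p$, $p>3$, has a unique maximal evolution. They also showed that it can end in finite time only if a length degenerates or the curvature is unbounded in $L^2$.

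Two kinds of results go beyond this time. The restarting theorems of~\cite{INS,LMPS} give short time existence from non-regular planar networks, and~\cite[Section~7]{SW} treats triple junctions with arbitrary positive angles in $\R^n$. They require information on the singular network which is not available in general. They also leave open what happens if singular times accumulate; this has been excluded for symmetric planar networks with two junctions~\cite{NS}. On the other hand, there are global weak solutions~\cite{Br,Il,KT1,SW,LT}, about whose structure much less is known. The best result we are aware of is planar: at almost every time the flow of Kim and Tonegawa consists of $W^{2,2}$ curves meeting at $0$, $60$ or $120$ degrees~\cite{KT2}. The introduction of the monograph~\cite{MNPS} lists as open both the accumulation problem and, in $\R^n$, the analysis of singularities and the continuation past them.

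We prove the following.

\begin{thm}[Global existence with countably many singular times]\label{main}
Let $n\ge2$ and let $\NN_0$ be a connected network in $\R^n$. There is a flow through singularities $(\NN_t)_{t\in[0,\infty)}$ starting from $\NN_0$ whose closed set $S$ of singular times is countable. The number of edges does not increase, and the homotopy type changes only finitely many times. If $\NN_0$ is an admissible initial datum for~\cite{GMP}, the flow can be chosen to extend the maximal solution constructed there.
\end{thm}

The terms are defined in Section~\ref{sec:def}. The initial network is any Lipschitz image of a finite graph. On each component of $[0,\infty)\setminus S$ the graph is fixed, the curvature is locally bounded in $L^2$, the curves move by curvature and the angle condition holds at every junction. Across $S$ we have Brakke's inequality, the network stays connected and all its cycles move continuously, which rules out trivial continuations.

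Outside $S$ the networks of Theorem~\ref{main} may be \emph{degenerate}, that is, some edges may have length zero. One can remove them by \emph{splittings}. A splitting deletes an edge of vanishing length, so that the curves at a multiple junction separate into two groups; see Section~\ref{sec:surgery}.

\begin{thm}[Global flow of regular networks]\label{regular}
If finitely many splittings are allowed, the flow in Theorem~\ref{main} can be chosen to be a smooth motion by curvature of regular networks on every component of $[0,\infty)\setminus S$, with $S$ still closed and countable. The networks may then become disconnected, and the cycles move continuously between the splitting times.
\end{thm}

We do not prove that $S$ is finite, nor that splittings and degenerate edges can be avoided simultaneously. No uniqueness is claimed. Networks are treated as immersed, also when $n=2$.

\smallskip

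Let us describe the proof. We alternate the classical flow of~\cite{GMP}, for a time $\delta^2$, with surgeries which replace subtrees of length $O(\delta)$ by definitely shorter ones, and then let $\delta\to0$. Alternating motion with length decreasing deformations is the idea of Brakke~\cite{Br} and Kim--Tonegawa~\cite{KT1}, and the use of cycles to prevent sudden vanishing comes from Ilmanen~\cite{Il}. In our scheme the combinatorial complexity never increases.

The central step is Theorem~\ref{epsreg}: if little length is dissipated in a parabolic cylinder, there is no surgery in a smaller one and the curvature is bounded there. The reason is that a surgery in an almost straight network cannot be undone. If the network became almost straight again, a calibration in the spirit of Maxwell's length formula for Steiner trees~\cite{GP} would show that it had lost no length. We combine this with a curvature estimate for trees which does not depend on the lengths of the edges, adapted from the planar estimates in~\cite{MNPS,MNP}.

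Huisken's monotonicity formula~\cite{Hu} and a stratification argument as in~\cite{W1} then show that uncountably many singular times would have to accumulate at a point where the flow looks like a multiple line. This is what one sees when a cusp runs along nearly coincident curves with infinite speed, and blow-up arguments alone do not exclude it. We show that at such an accumulation point the curves agree to infinite order. By analyticity a positive amount of length must then vanish instantaneously, which can happen only at countably many times.

\smallskip

The $\eps$-regularity theorem also describes the flow for large times. For smooth planar flows with a non-degenerate limit, convergence was proved in~\cite{PP}.

\begin{thm}[Long time behaviour]\label{longtime}
Along a sequence of times tending to infinity, the flow of Theorem~\ref{main} converges to a degenerate regular network with straight edges, possibly empty. If $\NN_0$ has no loops, then $S$ is bounded and $\NN_t$ converges as $t\to\infty$. The limit is the unique shortest network with its graph and its endpoints.
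\end{thm}

Section~\ref{sec:def} contains the definitions and the results on smooth solutions that we use. The flow is constructed in Section~\ref{sec:constr}, and $\eps$-regularity is proved in Section~\ref{sec:eps}. In Section~\ref{sec:count} we study the singular times and prove Theorems~\ref{main} and~\ref{regular}. Section~\ref{sec:long} contains the proof of Theorem~\ref{longtime}.

\section{Flows of Networks through Singularities}\label{sec:def}

\subsection{Networks and their motion by curvature}

Our graphs are finite and may have multiple edges and closed edges. Their vertices have order one (\emph{endpoints}) or three (\emph{junctions}). A component which is a circle without vertices counts as an edge.

\begin{defn}
A \emph{network} $\NN=(G,\gamma)$ is a graph $G$ with a continuous map $\gamma:G\to\R^n$ which is Lipschitz on each edge. Its \emph{length measure} is the push-forward of arclength under $\gamma$.
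\end{defn}

Edges may be constant. Vertices of higher order are therefore included, as they can be replaced by trees of constant edges. We denote by $P$ the finite set of images of the endpoints of $\NN_0$. All later endpoints lie over $P$, and several may lie over the same point.

Let $\widehat G$ be obtained from $G\sqcup P$ by gluing each endpoint to its image. Connectedness and homotopy type of a network refer to $\widehat G$, and the empty set counts as connected. A \emph{loop} is a simple closed curve in $\widehat G$. A \emph{cycle} is a set of edges with an even number of ends at each junction. We identify it with its image, a flat chain mod $2$ with boundary in $P$. For two cycles with the same boundary, $\mathbb F(z-z')$ is the least area of a chain mod $2$ bounding $z-z'$. The part of a network in a set $B$, and its components, always refer to $\gamma^{-1}(B)\subset G$.

\begin{defn}
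A network is \emph{regular} if its edges are regular curves of class $W^{2,2}$ and the three unit tangents pointing away from each junction add up to zero. It is \emph{degenerate regular} if the same holds with constant edges allowed, each of them being assigned a constant unit tangent (compare~\cite{MNPS}).
\end{defn}

We write $s$ for arclength, $\tau$ for the unit tangent and $\kk=\tau_s$ for the curvature vector.

\begin{defn}[Solutions]\label{sol}
A \emph{solution} on an open interval $I$ is a continuous map $\gamma:I\times G\to\R^n$ with fixed endpoints and $\gamma_t\in L^2_{\rm loc}$, such that every $(G,\gamma(t))$ is degenerate regular, $\int|\kk|^2\dd s$ is locally bounded on $I$, and $\gamma_t^\perp=\kk$ almost everywhere on the non-constant edges. It is a \emph{smooth solution} if $\gamma$ is smooth and the networks are regular.
\end{defn}

\begin{defn}[Flows through singularities]\label{flow}
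A \emph{flow through singularities} consists of connected networks $\NN_t$ and measures $\mu_t$, $t\ge0$, and of a closed null set $S\ni0$ of \emph{singular times}, with the following properties.
\begin{itemize}
\item[(a)] On each component of $[0,\infty)\setminus S$ the networks form a solution.
\item[(b)] $\mu_t$ is at least the length measure of $\NN_t$, with equality for $t=0$ and for $t\notin S$. For $0\le a<b$ and $0\le\varphi\in C^2_c((\R^n\setminus P)\times[0,\infty))$,
\[
\mu_b(\varphi)-\mu_a(\varphi)\le\int_a^b\!\!\int\big(\varphi_t+\nabla\varphi\cdot\kk-\varphi|\kk|^2\big)\dd\mu_t\dd t .
\]
\item[(c)] Every cycle $z_0$ of $\NN_0$ continues to cycles $z_t$ of $\NN_t$ with the same boundary and with $\mathbb F(z_t-z_{t'})\le L_0|t-t'|^{1/2}$, where $L_0$ is the length of $\NN_0$.
\end{itemize}
\end{defn}

Length may drop at a singular time. For instance, the handle of a spoon disappears when its loop collapses. From now on $N$ is twice the number of edges of $\NN_0$. It will bound the number of edges and of vertices of all our networks.

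\subsection{Preliminaries on smooth solutions}

We use three known results. Call a smooth regular network \emph{compatible} if $\kk=0$ at its endpoints and, at each junction, the three curvature vectors are the normal components of one vector.

\begin{itemize}
\item[(F1)] A regular network has a unique maximal evolution, which is a smooth solution for $t>0$. If the maximal time is finite, then the length of an edge has inferior limit zero or $\int|\kk|^2\dd s$ is unbounded~\cite[Theorems~1.1 and~1.2]{GMP}. For compatible data the evolution is continuous in $C^2$ up to $t=0$; see~\cite{BR} and~\cite[Section~4]{GMP}. For closed curves these facts are classical.

\item[(F2)] If smooth solutions converge as Brakke flows, in a parabolic cylinder, to a static line or a static regular triod of multiplicity one, then they converge smoothly in a smaller cylinder~\cite{W2},~\cite[Theorem~1.1]{SW}. By odd reflection the same holds for a half-line at a fixed endpoint.

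\item[(F3)] A graph $x'=u(x_1,t)\in\R^{n-1}$ moves by curvature if
\begin{equation}\label{graph}
u_t=\frac{u_{xx}}{1+|u_x|^2}.
\end{equation}
If $u$ is a smooth solution with $|u_x|\le1$ on $(-r,r)\times(-r^2,0]$, then
\[
|\partial_x^p\partial_t^qu(0,0)|\le d!\,C^d\,r^{1-d},\qquad d=p+2q\ge1,\quad C=C(n).
\]
\end{itemize}
In (F3), the components of $u_x$ solve $v_t=(av_x)_x$ with $\frac12\le a\le1$, so the De Giorgi--Nash and Schauder estimates bound every derivative. The factorial bound is then the interior Gevrey estimate for analytic parabolic systems~\cite{Fr},~\cite[Section~6]{Kr}.

Fix a smooth function $\zeta:\R^n\to[0,1]$ with compact support in $B_1$ and equal to $1$ on $B_{1/2}$.

\begin{lem}\label{local}
Consider a smooth solution. Suppose that at some time its part in $B_1$ is a forest with at most $N$ junctions and that $\int_{B_1}|\kk|^2\dd s\le M$. Then at this time
\[
\frac{\mathrm d}{\mathrm dt}\int\zeta^2|\kk|^2\dd s+\sup\zeta^2|\kk|^2\le C(n,N,M)\int_{B_1}|\kk|^2\dd s .
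\]
The same holds for any union of components of this part.
\end{lem}

\begin{proof}
Let $\nabla_s$ be the normal derivative. Under normal motion $\partial_t|\kk|^2=2\kk\cdot\nabla_s^2\kk+2|\kk|^4$ and $\partial_t\dd s=-|\kk|^2\dd s$. At a junction with velocity $V$, orient the three edges away from it and put $\lambda_q=V\cdot\tau_q$. Then $V=\kk_q+\lambda_q\tau_q$, and differentiating the angle condition gives $\sum_q(\nabla_s\kk_q+\lambda_q\kk_q)=0$. Hence $\sum_q\kk_q\cdot\nabla_s\kk_q=-\sum_q\lambda_q|\kk_q|^2$. At endpoints $\kk=0$. Put
\[
E=\int_{B_1}|\kk|^2\dd s,\qquad F=\int\zeta^2|\nabla_s\kk|^2\dd s,\qquad H=\int\zeta^2|\kk|^4\dd s .
\]
Integration by parts yields
\[
\frac{\mathrm d}{\mathrm dt}\int\zeta^2|\kk|^2\dd s\le-2F+H+C\sqrt{EF}+C\sqrt{EH}+\sum_{\text{junctions}}\sum_q\zeta^2\lambda_q|\kk_q|^2 .
\]
No two tangents at a junction are parallel, so $|V|$ is controlled by any two of the curvatures. Thus for $f=\zeta^2|\kk|^p$, $p=2,3$, each value of $f$ at a junction is at most $C$ times the sum of the other two. Since $f$ vanishes at all leaves of the forest, induction from the leaves gives $\sup f\le C\int|f_s|\dd s$. Therefore
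\[
\sup\zeta^2|\kk|^2\le C(E+\sqrt{EF}),\qquad H\le M\sup\zeta^2|\kk|^2,\qquad \sup\zeta^2|\kk|^3\le C\sqrt H(\sqrt E+\sqrt F),
\]
and Young's inequality concludes the proof.
\end{proof}

\section{Construction of the Flow}\label{sec:constr}

In this section constants depend only on $n$ and $N$.

\subsection{Existence for flat networks}

A network is \emph{$\theta$-flat} if it is smooth, regular and compatible, $|\kk|\le\theta$, and all its edges have length at least $1/\theta$.

\begin{lem}\label{step}
If $\theta$ is small, the evolution of a $\theta$-flat network exists on $[0,1]$ and satisfies $|\partial_s^3\gamma|\le1$ at time $1$.
\end{lem}

\begin{proof}
Let $[0,T)$, $T\le2$, be the largest interval on which the evolution exists, all edges are longer than $1/(2\theta)$, and $\int|\kk|^2\dd s<\theta$ on each arc of length one. On this interval, intrinsic balls of radius $20$ are $C^1$-close to segments or to pieces of regular triods. For $x\in\R^n$ consider the components of the network in $B_4(x)$ which meet $\overline B_1(x)$. They have bounded length and at most one junction. They neither merge nor split, because two arms issuing from a junction outside $B_3(x)$ cannot both meet $\overline B_1(x)$.

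Let $E(t)$ be the supremum of $\int\zeta^2(\cdot-x)|\kk|^2\dd s$ over all $x$ and all such components. Lemma~\ref{local} and a covering give $E(t)\le C\theta^2+C\int_0^tE$, so $E\le C\theta^2$. By the same lemma the speed of each junction has integral at most $C\theta$. The length $L$ of an edge decreases at most at the rate $C\theta^2L$ plus the speeds of its ends, so $L\ge3/(4\theta)$. By (F1), $T=2$.

As $\theta\to0$, the components above subconverge to static lines, half-lines or regular triods. The bound at time $1$ thus follows from (F2).
\end{proof}

We fix such a $\theta<1/100$.

\subsection{Existence of flows with surgery}\label{sec:surgery}

A \emph{reduction} is one of the following operations.
\begin{itemize}
\item[(R1)] Delete an edge of a loop.
\item[(R2)] If an edge $e$ joins an endpoint to a junction, remove $e$ and the junction, and prolong the other two curves along $e$. They become two endpoints over the same point of $P$.
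\item[(R3)] Delete an edge joining two junctions. This is a \emph{splitting}, and is used only for Theorem~\ref{regular}.
\end{itemize}
After a deletion we remove any edge left with a free end, and we erase vertices of order zero or two. Each reduction lowers the number of edges. Both (R1) and (R2) preserve connectedness, and (R2) preserves the homotopy type.

We describe the surgery at scale $1$. It depends on a large constant $A$ and a small constant $\eta>0$. Consider a compact subtree $Y\subset G$ of length at most $A$ which contains a neighbourhood of each of its junctions. A \emph{move} replaces $Y$ by a shortest tree with the same leaves, constant edges being allowed, provided that this saves length at least $\eta$. We choose a point of $\gamma(Y)$ and call it the \emph{centre} of the move. Moves preserve the number of edges and the homotopy type.

A \emph{surgery} has three stages.
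\begin{enumerate}
\item If a loop, or an edge from an endpoint to a junction, has length at most $A$, apply (R1) or (R2) to it. Otherwise perform a move, if there is one. Repeat as long as possible. This process terminates.

\item The surgery is \emph{exceptional} if it is the first one or involves a reduction, and \emph{ordinary} otherwise. In the first case mark the whole network. In the second case mark the points which belong to inserted trees. For each vertex within intrinsic distance $20$ of the marked set, replace its intrinsic ball of radius $10$ by a shortest tree with the same leaves, and mark this tree too.

\item On each edge, parametrised by arclength, choose a smooth function $\varrho$ with $0\le\varrho\le1$, $|\varrho'|\le1$ and $|\varrho''|\le C$, equal to $1$ within distance $2$ of the marked set and to $0$ at distance at least $6$ from it. Replace $\gamma$ by
\[
\tilde\gamma(s)=\int\gamma(s+\varrho(s)y)\,\chi(y)\dd y .
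\]
Here $\chi\ge0$ is a fixed even mollifier supported in $[-1,1]$, and edges are extended linearly beyond marked vertices.
\end{enumerate}
Surgery at scale $\delta$ is defined by scaling. We always take $\delta$ so small that distinct points of $P$ are more than $A\delta$ apart.

\begin{lem}\label{surgery}
The constants $A$ and $\eta$ can be chosen so that the following holds at scale $1$. An exceptional surgery produces a $\theta$-flat network. So does an ordinary surgery on a smooth compatible network with $|\partial_s^3\gamma|\le1$.

In the ordinary case let $x_j$ be the centres of the moves, and let $\mu^-,\mu^+$ be the length measures before and after the surgery. The network is unchanged outside $\bigcup_jB_C(x_j)$, and there is a measure $\nu\ge\eta\sum_j\boldsymbol\delta_{x_j}$ carried by this union such that, for Lipschitz $\varphi$,
\begin{equation}\label{jump}
|\mu^+(\varphi)-\mu^-(\varphi)+\nu(\varphi)|\le C\sum_j\Lip(\varphi;B_C(x_j)).
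\end{equation}
\end{lem}

\begin{proof}
Among four unit vectors, two form an angle smaller than $120$ degrees. Hence there is $c_0>0$ such that any $m\ge4$ points of a closed unit ball are joined by a tree of length at most $m-c_0$. Put $c=c_0/(2N+4)$ and $A=2N\theta^{-1}c^{-N-1}$.

Suppose that after the first stage an edge has length at most $2/\theta$. It joins two distinct junctions; let $p$ be one of them. For one of the radii $r=2\theta^{-1}c^{-j}$, $1\le j\le N+1$, no junction has intrinsic distance from $p$ in $(cr,r]$. The intrinsic ball of radius $r$ about $p$ has length at most $A$. It is therefore a tree without endpoints, with $4\le m\le N+2$ leaves and length at least $m(1-c)r$. Replacing it saves at least $c_0r/2\ge\eta$, a contradiction. So all edges are longer than $2/\theta$.

Let $o(1)$ refer to $\eta\to0$. Since no move is possible, each arc of length at most $20$ in an edge satisfies $\int|\tau-e|^2\dd s\le2\eta$, where $e$ is the direction of its chord. For the same reason, the three arms of length $10$ at a junction are $o(1)$-close to those of a regular triod. The trees inserted in the second stage are thus segments or regular triods close to the ones they replace. Afterwards we still have $\int|\tau-e|^2\dd s=o(1)$ on arcs of length at most $20$. On unmarked arcs of length one, interpolation with $|\partial_s^3\gamma|\le1$ gives $\kk=o(1)$.

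In the third stage $1-o(1)\le|\tilde\gamma_s|\le1$, because $\tilde\gamma_s$ is an average of $\tau$ with weight $(1+\varrho'y)\chi$. Where $\varrho\equiv1$ we have $\tilde\gamma_{ss}=(\tau-e)*\chi'=o(1)$. Elsewhere only unmarked points are involved, and
\[
\tilde\gamma_{ss}=\int\big[(1+\varrho'y)^2\,\kk(s+\varrho y)+\varrho''y\,(\tau(s+\varrho y)-e)\big]\chi(y)\dd y=o(1).
\]
Near each vertex the new network is either straight or unchanged. Hence it is $\theta$-flat.

Let $\nu$ consist of the length saved by each replacement, placed at its centre or vertex, and of the push-forward of $(1-|\tilde\gamma_s|)\dd s$. Every boundary point of the originally marked set is a leaf of an inserted tree, and each such tree has length at most $A$ and at most $N+2$ leaves. The parts changed in the last two stages can therefore be distributed among the moves so that the $j$-th move receives length at most $C$, contained in $B_C(x_j)$. This gives~\eqref{jump}.
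\end{proof}

A \emph{$\delta$-flow} starts with a surgery of $\NN_0$ at scale $\delta$, and then alternates smooth evolution for a time $\delta^2$ with surgery at scale $\delta$. By Lemmas~\ref{step} and~\ref{surgery} it exists for all times. It stays in the convex hull of $\NN_0$.

We consider sequences of $\delta$-flows with $\delta\to0$, and $o(1)$ now refers to this limit. We also allow \emph{interruptions}: at any time we may apply a reduction to a loop or an edge of length $o(1)$, and restart with an exceptional surgery. There are at most $N+1$ exceptional surgeries in all.

Let $\mu_t$ be the length measures of a $\delta$-flow. Its \emph{dissipation} $D$ is the measure $|\kk|^2\mu_t\dd t$ on space-time plus the measures $\nu$ of the ordinary surgeries, placed at their times. Each move gives an atom of mass at least $\eta\delta$. The total mass of $D$ is at most $L_0+o(1)$. Between exceptional surgeries, the first variation formula and~\eqref{jump} give
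\begin{equation}\label{balance}
\mu_b(\varphi)-\mu_a(\varphi)+\int\varphi\dd D=\int_a^b\!\!\int(\varphi_t+\nabla\varphi\cdot\kk)\dd\mu_t\dd t+O\Big(\delta\int\Lip\big(\varphi(\cdot,t);B_{C\delta}(x)\big)\dd D\Big),
\end{equation}
where $D$ is restricted to the period between the two networks. An exceptional surgery increases $\mu_t(\varphi)$ by at most $o(1)\|\varphi\|_{C^1}$ if $\varphi\ge0$.

For $X=(x,t)$ and $t'<t$ put
\[
\Phi_X(y,t')=(4\pi(t-t'))^{-1/2}\exp\Big(-\frac{|y-x|^2}{4(t-t')}\Big).
\]

\begin{lem}\label{mass}
For $t>0$ and $r\ge\delta$ we have $\mu_t(B_r(x))\le C(1+L_0t^{-1/2})\,r$.
\end{lem}

\begin{proof}
Let $\Psi$ be the spatial convolution of $\Phi_{(x,t+r^2)}$ with the probability density proportional to $e^{-|y|/(K\delta)}$. Then $|\nabla\Psi|\le\Psi/(K\delta)$. If $K$ is a large constant, neither a single move nor, by~\eqref{jump}, an ordinary surgery increases the integral of $\Psi$. An exceptional surgery multiplies it by at most $C$.

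During smooth evolution Huisken's formula~\cite{Hu,MNT} applies to each kernel in the convolution. The junction terms cancel, and each endpoint $p$ contributes at most $\int|\nabla\Phi(p,t')|\dd t'\le\frac12$. Since $\Psi\le t^{-1/2}$ at time $0$ and $\Psi\ge c/r$ on $B_r(x)$ at time $t$, the claim follows.
\end{proof}

In the absence of splittings, cycles are carried along a $\delta$-flow. In a replaced tree there is a unique chain with the same boundary as the old one. In (R1) we first add the loop to the cycles which contain the deleted edge, and (R2) does not change the chains. There are $O(L_0/\delta)$ moves, each sweeping area $O(\delta^2)$, so all surgeries together sweep area $o(1)$. Smooth evolution sweeps area at most $\iint|\kk|\dd\mu_t\dd t$. Thus
\begin{equation}\label{cycles}
\mathbb F(z_t-z_{t'})\le(L_0+o(1))|t-t'|^{1/2}+o(1).
\end{equation}

\subsection{The limit flow}\label{sec:limit}

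Take $\delta_i$-flows with $\delta_i\to0$. We first remove short loops. Suppose that, along a subsequence, there are loops of length $o(1)$ at bounded times $t_i$ later than all interruptions made so far. The possible limits of such $t_i$ form a closed set. Choose the smallest one, pass to the corresponding subsequence, and interrupt at $t_i$ with (R1). This can be repeated at most $N$ times.

After passing to a further subsequence, the times of the exceptional surgeries tend to infinity or to points of a finite set $\EE\ni0$. By construction, \emph{on each compact interval disjoint from $\EE$ the lengths of all loops are bounded below, uniformly for large $i$.}

By~\eqref{balance}, $\mu^i_b(\varphi)\le\mu^i_a(\varphi)+C_\varphi\sqrt{b-a}+o(1)$ for $a<b$ and $0\le\varphi\in C^1(\R^n)$. The usual diagonal argument gives a subsequence with $\mu^i_t\to\mu_t$ for every $t$ and $D^i\to D$. By~\eqref{cycles} we may assume that all cycles converge for every $t$. A time $t$ is \emph{atomic} if $D(\R^n\times\{t\})>0$. There are at most countably many atomic times, and $\mu_t$ is continuous at every other $t\notin\EE$.

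For almost every $t$, Fatou's lemma gives a subsequence with bounded $\int|\kk^i|^2\dd s$. With constant speed parametrisations, any such subsequence subconverges, weakly in $W^{2,2}$ and with uniformly convergent unit tangents, to a degenerate regular network with length measure $\mu_t$. Its tangent lines and curvature vectors are determined by $\mu_t$, because for two $W^{2,2}$ curves they agree almost everywhere on the intersection. Lower semicontinuity gives $D\ge|\kk|^2\mu_t\dd t$.

On a degenerate regular network,
\[
\int\nabla\varphi\cdot\kk\dd s=-\int\nabla^2\varphi(\tau,\tau)\dd s+O\big(\max_P|\nabla\varphi|\big).
\]
The times with $\int|\kk^i|^2\dd s>M$ have measure $O(L_0/M)$, so the integrals of $\nabla^2\varphi(\tau,\tau)$ converge in $L^1_{\rm loc}(\mathrm dt)$. Hence, if $[a,b]\cap\EE=\emptyset$ and $a,b$ are not atomic,
\begin{equation}\label{limit}
\mu_b(\varphi)-\mu_a(\varphi)+\int_{\R^n\times(a,b)}\varphi\dd D=\int_a^b\!\!\int\big(\varphi_t-\nabla^2\varphi(\tau,\tau)\big)\dd\mu_t\dd t+O\Big(\int_a^b\max_P|\nabla\varphi|\dd t\Big).
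\end{equation}
For $\varphi\ge0$ the inequality ``$\le$'' holds for all $0\le a<b$. In particular the inequality in Definition~\ref{flow}(b) holds.

\section{Regularity Where the Dissipation Is Small}\label{sec:eps}

In this section and the next we fix a compact interval $J\subset(0,\infty)\setminus\EE$, and all times lie in its interior. For large $i$, Lemma~\ref{mass} gives $\mu^i_t(B_r(x))\le\Lambda r$ for $r\ge\delta_i$. Constants may now depend on $\Lambda$ too.

There is $r_0>0$ such that a ball of radius $r_0$ contains no loop and at most one point of $P$. In such a ball the network is a forest, and each component has at most one endpoint and at most $N+2$ leaves. In particular each component reaches the boundary, so
\begin{equation}\label{lower}
\mu^i_t(B_r(y))\ge r\qquad\text{for $y$ on the network and $r\le r_0$.}
\end{equation}
The next two results concern a single $\delta$-flow of our sequence, and we omit the index $i$.

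\begin{prop}[A move cannot be undone]\label{noreturn}
There are $\eps_1,c_1>0$ with the following property. Suppose that a move with centre $x_0$ takes place at time $t_0$, that $\delta\le r\le r_0$, and that just before the surgery $r\int_{B_r(x_0)}|\kk|^2\dd s\le\eps_1$. Then
\[
D\big(B_r(x_0)\times[t_0,t_0+r^2]\big)\ge c_1r .
\]
\end{prop}

\begin{proof}
Let $(x_0,t_0)=(0,0)$. We write $\NN^-$ and $\mu^-$ for the network and its measure just before the surgery.

\emph{Step 1: a gap.} For small $\lambda>0$ put $\alpha=\lambda^5$. In Step 3 we choose $K=K(\lambda)\ge\alpha^{-4}$ large and then $\lambda'=\lambda'(\lambda)\le\alpha^2/K$ small. Starting from a small constant $\lambda_0$, define $\lambda_{j+1}=\lambda'(\lambda_j)$.

The part of $\NN^-$ in $B_{r/2}$ is covered by at most $M=2\Lambda+N$ arcs, each being a component of an edge in $B_r$. Their total curvature is at most $\sqrt{\Lambda\eps_1}$. Choose a unit tangent on each arc, and let $V$ consist of these vectors and their opposites. Consider the numbers $|w|$ and $\big||w|-1\big|$, where $w$ is a sum of at most $N+2$ elements of $V$, repetitions allowed. There are boundedly many of them. So for some $\lambda=\lambda_j$ with $j$ bounded,
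\begin{equation}\label{gap}
\text{each of these numbers is at most $\lambda'$ or larger than $\lambda$.}
\end{equation}
We choose $\eps_1$ so that $\sqrt{\Lambda\eps_1}\le\lambda'$ for all these finitely many $j$.

\emph{Step 2: a scale.} Put $f(\sigma)=D(B_{K\sigma}\times[0,\sigma^2])$. If $f(\sigma)>\alpha\sigma$ for $\sigma=r/(2K)$, we are done. Suppose not. Since $f\ge\eta\delta$, repeated halving gives $\sigma\le r/(2K)$ with $f(\sigma)\le\alpha\sigma$ and $f(\sigma/2)>\alpha\sigma/2$. Rescale so that $\sigma=1$. Then $\delta\le\alpha/\eta$ and
\begin{equation}\label{scale}
D(B_K\times[0,1])\le\alpha,\qquad D(B_{K/2}\times[0,\tfrac14])>\alpha/2 .
\end{equation}
Choose $t\in(\frac14,1)$, not a surgery time, at which $\int_{B_K}|\kk|^2\dd s\le2\alpha$, and call the network at this time $\NN^+$. We will show that $\NN^+$ is too long for~\eqref{scale}. Note that the arcs of $\NN^-$ in $B_K$ are $CK\lambda'$-close in $C^1$ to at most $M$ lines with directions in $V$.

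\emph{Step 3: a sphere.} By averaging there is $R\in[K/2,K-10]$ for which the shell $U=\{||x|-R|<4\}$ has the following properties. It contains no vertex of $\NN^\pm$. Each of the lines either misses a neighbourhood of $U$ or crosses it at an angle bounded below. Moreover,
\[
D(U\times[0,1])+\int_{\NN^+\cap U}|\kk|^2\dd s\le\frac CK,\qquad \mu^-(U)+\mu_t(U)+\int_0^1\mu_{t'}(U)\dd t'\le C .
\]
If $\varphi$ is $1$-Lipschitz and $\nabla\varphi$ is supported in $U'=\{||x|-R|\le3\}$, then~\eqref{balance} and the Cauchy--Schwarz inequality give
\begin{equation}\label{shell}
\Big|\mu_t(\varphi)-\mu^-(\varphi)+\int_{\R^n\times[0,t]}\varphi\dd D\Big|\le CK^{-1/2}.
\end{equation}

The components of $\NN^\pm$ in $U$ which meet $U'$ are boundedly many arcs of bounded length. As $K\to\infty$ and $K\lambda'\to0$ they subconverge, after translations, to segments crossing a slab. By~\eqref{shell} the two families of segments have the same length measure in the middle of the slab, so they coincide. Therefore, for $K$ large and $\lambda'$ small, the arcs of $\NN^-$ and $\NN^+$ can be paired so that they are $\alpha^2$-close in $C^1$.

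In particular $\NN^\pm$ cross $\partial B_R$ at points $y_q^\pm$, $1\le q\le m\le2M$, with $|y_q^+-y_q^-|\le C\alpha^2$. There are $v_q\in V$ which differ from the outward tangents by at most $\lambda'$ at $y_q^-$ and by at most $C\alpha^2$ at $y_q^+$. Let $L^\pm$ be the length of $\NN^\pm$ in $B_R$. Applying~\eqref{shell} to $\varphi=\min\{1,(R+1-|x|)_+\}$ and using~\eqref{scale}, we obtain
\begin{equation}\label{drop}
L^--L^+\ge\alpha/2-C\alpha^2 .
\end{equation}

\emph{Step 4: the edges of $\NN^+$ are almost straight.} Let $y\in\overline B_R$ lie on $\NN^+$ at distance at least $\rho\in(0,1]$ from $\NN^-$. Testing~\eqref{balance} with $(\rho-|x-y|)_+$ and using~\eqref{lower} gives $\rho^2\le C\sqrt\alpha$. So in $\overline B_R$ the network $\NN^+$ lies within $C\alpha^{1/4}$ of the lines.

On an arc of length at most one, the tangent oscillates by at most $\sqrt{2\alpha}$. An arc of length one contains two points at distance at least $1/(2M)$ which are close to the same line. Its tangent is therefore within $C\alpha^{1/4}$ of $V$. By~\eqref{gap}, two elements of $V$ are either $\lambda'$-close or more than $\lambda$ apart, and $C\alpha^{1/4}=C\lambda^{5/4}$ is much smaller than $\lambda$. By continuity the tangent oscillates by at most $C\alpha^{1/4}$ along every edge of the forest $\NN^+\cap\overline B_R$, however long the edge is.

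\emph{Step 5: calibration.} Let $p$ be the point of $P$ in $B_R$ if there is one, and $p=0$ otherwise. Integrating $\partial_s((\gamma-p)\cdot\tau)=1+(\gamma-p)\cdot\kk$ over $\NN^-\cap B_R$ gives
\begin{equation}\label{maxwell}
L^-\le\sum_qv_q\cdot(y_q^--p)+CK\lambda' .
\end{equation}
Let $Y$ be a component of $\NN^+\cap\overline B_R$. Root it at its endpoint if it has one, and at any leaf otherwise, and orient its edges away from the root. For an edge $e$, let $\xi_e$ be the sum of the $v_q$ over the leaves beyond $e$. By the angle condition and Step 4, $\xi_e$ is within $C\alpha^{1/4}\le\lambda$ of the tangent of $e$. Now~\eqref{gap} gives the much better bound $|\xi_e|\le1+\lambda'$. In the same way, if $Y$ has no endpoint, the sum of all its $v_q$ has norm at most $\lambda'$. Hence
\[
(1+\lambda')\,\mathrm{length}(Y)\ge\sum_e\int_e\xi_e\cdot\tau\dd s=\sum_{q\in Y}v_q\cdot(y_q^+-\mathrm{root})\ge\sum_{q\in Y}v_q\cdot(y_q^+-p)-2K\lambda' .
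\]
Summing over $Y$ and using~\eqref{maxwell} and $K\lambda'\le\alpha^2$, we get $L^+\ge L^--C\alpha^2$. This contradicts~\eqref{drop} if $\lambda_0$ is small.
\end{proof}

For $X=(x,t)$ let $Z_r(X)=B_r(x)\times(t-r^2,t+r^2)$.

\begin{thm}[$\eps$-regularity]\label{epsreg}
There is $\eps_0>0$ with the following property. Let $\eps\le\eps_0$, $4r\le r_0$, $\delta\le\eps r$ and $D(Z_{4r}(X))\le\eps r$. Then no move has its centre in $Z_r(X)$, and $r\int_{B_r(x)}|\kk|^2\dd s\le C\eps$ at all times of $Z_r(X)$.
\end{thm}

\begin{proof}
Let $X=0$ and $r=1$. By the Hardy--Littlewood maximal inequality in the variable $|x|$, there is $R\in(2,3)$ with
\begin{equation}\label{sphere}
D\big(Z_4\cap\{||x|-R|\le d\}\big)\le C\eps d\qquad\text{for all }d>0 .
\end{equation}
So at the times of $Z_4$ all centres of moves have distance at least $c\delta/\eps$ from $\partial B_R$. For small $\eps_0$, a surgery changes the network in $B_R$ only if one of its centres lies in $B_R$.

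Choose $t_1\in(-2,-1)$, not a surgery time, at which $\int_{B_4}|\kk|^2\dd s\le\eps$. Let $t_2$ be the first time in $(t_1,1)$ with a centre in $B_R$, or $t_2=1$ if there is none. For $x\in B_R$ put $d=d(x)=R-|x|$ and $\zeta_x=\zeta(2(\cdot-x)/d)$. The function
\[
Q(t)=\sup_{x\in B_R}d(x)\int\zeta_x^2|\kk|^2\dd s
\]
is continuous on $[t_1,t_2)$, and $Q(t_1)\le3\eps$. As long as $Q\le1$, a covering gives $d\int_{B_{d/2}(x)}|\kk|^2\dd s\le C$. Lemma~\ref{local}, rescaled, and~\eqref{sphere} then yield
\[
\int\zeta_x^2|\kk|^2\dd s\le\eps+Cd^{-2}D\big(B_{d/2}(x)\times[t_1,t]\big)\le C\eps/d .
\]
Hence $Q\le C\eps$ on all of $[t_1,t_2)$.

If $t_2<1$, let $x\in B_R$ be a centre at time $t_2$. Proposition~\ref{noreturn} applies with radius $d(x)/4$ and contradicts~\eqref{sphere} for small $\eps_0$. So $t_2=1$, and the theorem follows.
\end{proof}

We return to the limit flow. A point $X$ is \emph{regular} if it has a neighbourhood in which, for all large $i$, there are no centres of moves and $\int|\kk^i|^2\dd s$ is bounded uniformly in $i$ and in time. Otherwise it is \emph{singular}. Regular points form an open set. By Theorem~\ref{epsreg},
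\begin{equation}\label{singular}
D\big(\overline{Z_{4r}(X)}\big)\ge\eps_0r\qquad\text{if $X$ is singular and $4r\le r_0$.}
\end{equation}

\section{Countability of the Singular Times}\label{sec:count}

This section is devoted to the following statement, from which the existence theorems will follow.

\begin{prop}\label{countable}
At most countably many times carry a singular point.
\end{prop}

Let $\MM$ be the closure of $\bigcup_t\spt\mu_t\times\{t\}$. By~\eqref{lower} and~\eqref{balance}, limits of points on the approximating flows lie in $\MM$. The bound~\eqref{lower} passes to $\mu_t$, so the analogous statement holds for blow-up sequences. Testing~\eqref{limit} with $(9-|y|^2-2(t+2))_+^3$ and its rescalings gives
\begin{equation}\label{upper}
D(Z_r(X))\le C\mu_{t-2r^2}(B_{4r}(x))\le Cr\qquad\text{if }B_{4r}(x)\cap P=\emptyset .
\end{equation}

\subsection{Blow-up limits}

Let $X=(x,t)$. Inserting $\Phi_X$ in~\eqref{limit} gives Huisken's formula. The density $\Theta(X)=\lim_{a\uparrow t}\mu_a(\Phi_X)$ exists, and for non-atomic $a<t$
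\begin{equation}\label{huisken}
\begin{split}
\mu_a(\Phi_X)-\Theta(X)={}&\int_{\R^n\times(a,t)}\Phi_X\dd\big(D-|\kk|^2\mu_{t'}\dd t'\big)\\
&+\int_a^t\!\!\int\Phi_X\Big|\kk+\frac{(y-x)^\perp}{2(t-t')}\Big|^2\dd\mu_{t'}\dd t'+O(t-a).
\end{split}
\end{equation}
The error comes from the points of $P\setminus\{x\}$, and is uniform when $x$ stays away from them.

A sequence $X_j=(x_j,t_j)\to X$ is \emph{steady} if $\Theta(X_j)\to\Theta(X)$ and either $x\notin P$ or $x_j=x$ for all $j$. Constant sequences are steady.

\begin{lem}\label{cone}
Let $X_j\to X$ be steady and $r_j\to0$. Rescale the flow parabolically about $X_j$ by $1/r_j$. Then the rescaled dissipations tend to zero on compact subsets of $\{t<0\}$. If $x\notin P$, then along a subsequence the rescaled measures converge for all $t<0$ to one finite sum of half-lines from the origin, the \emph{limit cone}. It is not zero if the $X_j$ are singular.
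\end{lem}

\begin{proof}
Use~\eqref{huisken} at $X_j$, let $j\to\infty$ and then $a\uparrow t$. It follows that for the rescaled flows both integrals in~\eqref{huisken} tend to zero on bounded time intervals.

On the rescaled network at a time $t<0$ consider $\omega=e^{|y|^2/4t}\,y\wedge\tau$. Then
\[
\omega_s=e^{|y|^2/4t}\,y\wedge\Big(\kk-\frac{y^\perp}{2t}\Big).
\]
The three values of $\omega$ at a junction add up to zero, and $\omega$ vanishes at an endpoint at the origin. For fixed $R$ and large $j$ the network is a forest in $B_R$, with no other endpoints. Integrating over the subtree on one side of a point, we get
\[
\sup_{B_R}|\omega|\le\int_{B_R}|\omega_s|\dd s+(N+2)R\,e^{R^2/4t}.
\]
Let $j\to\infty$ and then $R\to\infty$. We conclude that $y^\perp$, and hence $\kk$, tends to zero in $L^2$ on compact subsets of $\{t<0\}$. So the dissipations tend to zero there.

If $x\notin P$, the limit measures do not depend on $t<0$ by~\eqref{limit}. They come from degenerate regular networks with $y^\perp=0$, which have no junction away from the origin and so consist of half-lines. The last assertion follows from~\eqref{singular} and~\eqref{upper}.
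\end{proof}

\subsection{Flows in thin tubes}

We write $x=(x_1,x')$ and $Q_h=(-h,h)^n$. We say that the flow \emph{consists of $m$ sheets} in a region of space-time if, on compact parts of it and for large $i$, the approximating flows are unaffected by surgery and consist of $m$ graphs over the $x_1$-axis with slope at most $1$. By (F3) these graphs subconverge smoothly to solutions $u_1,\dots,u_m$ of~\eqref{graph}, the \emph{sheets}. They may intersect or coincide.

\begin{lem}\label{criterion}
For every small $\beta>0$ there is $c>0$ with the following property. Suppose that in $B_1$ a degenerate regular network is a forest without endpoints, has $\int|\kk|^2\dd s\le c$, and lies within distance $c$ of a line. Then in $B_{1/2}$ it has no junctions, and its tangents make an angle at most $\beta$ with the line.
\end{lem}

\begin{proof}
At a junction one of the tangents makes an angle at least $30$ degrees with the line. So if the claim fails, then $\tau\cdot e\ge\sin\beta$ at some point in $B_{1/2}$, for a unit vector $e$ normal to the line. Follow the network from there. At each junction the incoming tangent is the sum of the two outgoing ones, and we take the one with the larger $e$-component. Along a path of length $\frac12$ we then have $\tau\cdot e\ge2^{-N}\sin\beta-\sqrt c$. For small $c$ this path leaves the tube.
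\end{proof}

Suppose that the limit cone in Lemma~\ref{cone} is contained in a line. By Theorem~\ref{epsreg} and Lemma~\ref{criterion}, on any compact subset of $\{t<0\}$ the rescaled flows eventually consist of $m$ sheets over this line, with slopes tending to zero. The cone is then the whole line with multiplicity $m$, and $m=\Theta(X)$ by~\eqref{huisken}.

In the next two lemmas the flow may have been rescaled. The cubes involved are assumed to correspond to regions of size much smaller than $r_0$ and than their distance from $P$.

\begin{lem}\label{barrier}
Let $U$ solve~\eqref{graph} on $[-h,h]\times[a,b]$, with $|U_x|\le1$ and $(b-a)|U_{xx}|^2\le1$. Put $f=|x'-U(x_1,t)|^2$. Suppose that $f\le\alpha$ on $\spt\mu_a\cap Q_h$ and $f\le\beta$ on $\MM\cap(\overline Q_h\times[a,b])$. Then for $0<d<h$
\[
f\le C\big(\alpha+\beta e^{-d/\sqrt{b-a}}\big)\qquad\text{on }\MM\cap\big(Q_{h-d}\times(a,b)\big).
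\]
\end{lem}

\begin{proof}
For a unit vector $\tau=(\tau_1,\tau')$ put $v=\tau'-\tau_1U_x$. Then $|\tau_1^2-(1+|U_x|^2)^{-1}|\le C|v|$. With $\lambda=(b-a)^{-1/2}$ it follows that
\[
f_t-\nabla^2f(\tau,\tau)=-2|v|^2+2(x'-U)\cdot U_{xx}\Big(\tau_1^2-\frac1{1+|U_x|^2}\Big)\le C\lambda^2f .
\]
We may assume $\beta>0$. The function
\[
F=e^{-C\lambda^2(t-a)}f-\alpha-2\beta\sum_{l=1}^n\sum_\pm e^{\lambda(\pm x_l-h)+\lambda^2(t-a)}
\]
satisfies $F_t-\nabla^2F(\tau,\tau)\le0$ for all unit $\tau$. It is non-positive on $\spt\mu_a\cap Q_h$ and negative on $\MM$ near $\partial Q_h$. Testing~\eqref{limit} with $F_+^3$ in $Q_h$ shows that $F\le0$ on $\MM\cap(Q_h\times(a,b))$.
\end{proof}

\begin{lem}\label{tube}
Let $1\le h\le2$, let $I\subset[-1,1]$ be an interval and let $\rho$ be small. Suppose that
\[
|x'-U(x_1,t)|\le\rho^{9/4}\qquad\text{on }\MM\cap(Q_h\times I),
\]
where $|U|,|U_x|\le\frac12$ and $|U_t|+|U_{xx}|\le\rho^{-1/2}$. Let $o(1)$ refer to $\rho\to0$.
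\begin{itemize}
\item[(i)] At all times in $I$ outside a set of measure $\rho^2$, the network in $Q_{h-\rho}$ is a union of graphs with slopes $U_x+o(1)$. We call these times \emph{good}.
\item[(ii)] Suppose that the number of graphs is $m$ at all good times. Let $I'$ be the set of times in $I$ at distance more than $20\rho^2$ from $\partial I$. Then all points of $Q_{h-\sqrt\rho}\times I'$ are regular, and the flow consists of $m$ sheets there.
\end{itemize}
\end{lem}

\begin{proof}
By~\eqref{upper}, $\int_{Q_2}|\kk|^2\dd s\le\rho^{-17/8}$ outside a set of times of measure $C\rho^{17/8}$. Lemma~\ref{criterion}, applied in balls of radius $\rho^{35/16}$, gives (i).

For (ii) let $Y=(y,t)$ be a point of the region. Choose non-atomic good times $a<t<b$ whose distances from $t$ lie between $17\rho^2$ and $20\rho^2$. For fixed large $K$ let $\varphi=\zeta((\cdot-y)/(K\rho))$. At scale $\rho$ the networks at times $a$ and $b$ are $C^1$-close to $m$ copies of the same line, so $\mu_a(\varphi)-\mu_b(\varphi)=o(\rho)$. By~\eqref{limit},
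\[
D\big(\overline{Z_{4\rho}(Y)}\big)\le o(\rho)+C\rho/K .
\]
As $K$ is arbitrary, the left side is $o(\rho)$. Now apply Theorem~\ref{epsreg} and Lemma~\ref{criterion} at scale $\rho$ to the approximating flows.
\end{proof}

\subsection{Accumulation of singular points}

Define the \emph{thickness} of the flow by
\[
T(X,r)=\inf_{\text{lines }\ell}\ \sup\big\{\operatorname{dist}(y,\ell):(y,t')\in\MM\cap Z_r(X)\big\}\le r .
\]

\begin{lem}\label{affine}
Let $X_j\to X$ be a steady sequence of singular points with $x\notin P$, let $\rho_j\to0$, and suppose that $T_j=T(X_j,\rho_j)>0$. Suppose also that for each $R\ge1$ we have $T(X_j,R\rho_j)\le CR^{3/2}T_j$ for large $j$. Rescale about $X_j$ by $1/\rho_j$ and pass to a subsequence with a limit cone.
\begin{itemize}
\item[(i)] If the cone is a line, then along a further subsequence there is a non-zero affine map $l$ on this line with the following property. Whenever the rescalings of points $Y_j$ converge to $(y,0)$, with $y$ on the line,
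\[
\sup_{|z-y|\le\vartheta/2}|l(z)|\le C\liminf_j\frac{T(Y_j,\vartheta\rho_j)}{T_j}\qquad\text{for all }\vartheta>0 .
\]
\item[(ii)] For $p\in\{\frac12,\frac32\}$, it is impossible that $\limsup_jT(X_j,\vartheta\rho_j)/T_j\le C\vartheta^p$ for all $\vartheta>0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Lemma~\ref{barrier}, with $U=0$ and large cubes, shows that the rescaled supports converge into the line locally in all of space-time. So $\eps_j=T_j/\rho_j\to0$. Choose the $x_1$-axis parallel to an almost optimal line for $T_j$. The optimal lines for two consecutive dyadic radii approximate the same sheet. Summing their differences, we find that the rescaled support in $Z_R$ lies within $C\eps_jR^{3/2}$ of the axis for large $j$.

The sheets divided by $\eps_j$ therefore subconverge to solutions of the heat equation on $\R\times(-\infty,0)$ with growth of order at most $\frac32$. These are affine and independent of time. Suppose that they all equal the same map $l_0$. Apply Lemma~\ref{barrier} on $Q_R\times[-2,2]$ with $U=\eps_jl_0$, $\alpha=o(\eps_j^2)$ and $\beta=CR^3\eps_j^2$. It gives
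\[
\eps_j\le\eps_j\big(o(1)+CR^{3/2}e^{-R/4}\big),
\]
which is false for large $R$. So two of the limits differ, and we let $l$ be their difference. The estimate follows by looking at the two sheets at time $-\vartheta^2/2$.

(ii) If the cone is not a line, then $\liminf_j T(X_j,\vartheta\rho_j)/T_j\ge c\vartheta$ for all $\vartheta$. If it is a line, (i) gives the same bound when $l$ is not constant, and the lower bound $c$ when it is. Each of these is incompatible with $C\vartheta^p$ as $\vartheta\to0$ or as $\vartheta\to\infty$.
\end{proof}

\begin{lem}\label{decay}
Let $X_j\to X$ be a steady sequence of singular points with $t_j\ne t$. Then $t_j-t=o(|x_j-x|^2)$; in particular $x\notin P$. Moreover $T(X,r)=O(r^{3/2})$ as $r\to0$.
\end{lem}

\begin{proof}
Suppose that $|x_j-x|^2\le C|t_j-t|$ along a subsequence. Rescale by $|t_j-t|^{-1/2}$ about the later of the points $X_j$ and $X$. The earlier one becomes a singular point in a bounded part of $\{t=-1\}$. This contradicts Lemma~\ref{cone} and~\eqref{singular}, and proves the first assertion.

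Put $r_j=|x_j-x|$ and suppose that $T(X,r)r^{-3/2}$ is unbounded. Fix a small $r_*>0$ and let $\rho_j$ maximise this quantity on $[r_j,r_*]$ up to a factor $2$. Then $\rho_j\to0$, and with $T_j=T(X,\rho_j)$ we have
\[
T(X,\vartheta\rho_j)\le2\vartheta^{3/2}T_j\qquad\text{for }r_j\le\vartheta\rho_j\le r_* .
\]
By Lemma~\ref{affine}(ii), applied to the constant sequence $X$, the ratio $\rho_j/r_j$ is bounded. After rescaling about $X$ by $1/\rho_j$, the points $X_j$ thus subconverge to $(y,0)$ with $y\ne0$. By Lemma~\ref{cone} the limit is a cone both about $0$ and about $y$, so it is the line through these points. Let $l$ be given by Lemma~\ref{affine}(i).

We claim that, both for $Y_j=X$ and for $Y_j=X_j$,
\[
T(Y_j,\sigma)\le C(\sigma/\rho_j)^{1/2}T_j\qquad\text{for }0<\sigma\le\rho_j .
\]
Suppose not, and let $\sigma_j$ maximise $T(Y_j,\sigma)\sigma^{-1/2}$ on $(0,\rho_j]$ up to a factor $2$. Since $T(Y_j,\rho_j)\le T(X,3\rho_j)\le CT_j$, we have $\sigma_j/\rho_j\to0$ along a subsequence. This contradicts Lemma~\ref{affine}(ii) for $Y_j$, $\sigma_j$ and $p=\frac12$.

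The claim gives $l(0)=l(y)=0$, which is impossible for a non-zero affine map.
\end{proof}

\begin{lem}\label{horn}
Let $X=(0,0)$ be singular, with $0\notin P$ and $T(X,r)=O(r^{3/2})$. Then $m=\Theta(X)$ is a positive integer, and there is a line $\ell$ such that $\MM\cap Z_r(X)$ lies within $O(r^{3/2})$ of $\ell$. Let the $x_1$-axis make an angle less than $1/100$ with $\ell$. For some $\sigma_*\in(0,1)$ the flow consists of $m$ sheets with slopes at most $1/50$ in
\[
\{(x,t):x\in Q_{|t|^{3/7}},\ -\sigma_*<t<0\}.
\]
On $\Omega=\{|x_1|\le\frac12|t|^{3/7},\ -\sigma_*^2/4\le t<0\}$ the sheets satisfy
\begin{equation}\label{gevrey}
|\partial_x^p\partial_t^qu|\le C^d(d!)^{C},\qquad d=p+2q\ge1,\quad C=C(n,\sigma_*).
\end{equation}
\end{lem}

\begin{proof}
All limit cones at $X$ have thickness zero, so they are lines of multiplicity $m$. The optimal lines for consecutive dyadic radii converge at the rate $r^{1/2}$, which gives $\ell$.

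Take $\ell$ as the axis for the moment and rescale by $1/r$. We apply Lemma~\ref{tube} with $U=0$, $h=2$, $\rho=r^{1/5}$ and $I=[-1,-\rho^2]$; the tube has radius $O(\rho^{5/2})$. At a time $t\in I$ the mass in $B_{\sqrt{|t|}}$ is $(2m+o(1))\sqrt{|t|}$, so the number of graphs is $m$. In the original variables we obtain $m$ sheets, with slopes $o(1)$, in $Q_r\times(-r^2/2,-21r^{12/5})$. Since $\frac5{12}<\frac37$, these regions cover the asserted one, also after a rotation of the axes.

Let $(x_1,t)\in\Omega$, $t_1=-\sigma_*^2/4$ and $t'\in[t_1,t]$. At $(x_1,t')$ we can use (F3) with radius $\frac12|t'|^{3/7}$. Expand $\partial_x^p\partial_t^qu(x_1,\cdot)$ about $t_1$ by Taylor's formula with $k=3d+7$ terms. As $|t-t'|\le|t'|$, the integrand of the remainder is at most
\[
(d+2k)!\,C^{d+2k}\,|t'|^{\,k-1-\frac37(d+2k)}=(7d+14)!\,C^{7d+14}.
\]
The terms at $t_1$ are bounded by (F3) in the same way. This proves~\eqref{gevrey}.
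\end{proof}

The set $\Omega$ is convex, so by~\eqref{gevrey} the sheets have Taylor expansions at $X$.

\begin{lem}\label{flat}
In the situation of Lemma~\ref{horn}, suppose that all sheets have the same Taylor series at $X$. Then the time of $X$ is atomic.
\end{lem}

\begin{proof}
By~\eqref{gevrey} and Taylor's formula of optimal order, there is $b>0$ such that the differences $w=u_q-u_1$ satisfy
\begin{equation}\label{tiny}
|w(x_1,t)|\le\exp(-|t|^{-b})\qquad\text{for }|x_1|\le\sqrt{|t|}
\end{equation}
and small $|t|$. Let $a\in(0,\frac18)$ and then $\sigma_0>0$ be small. After a sufficiently strong parabolic magnification,~\eqref{tiny} holds for $-1<t<0$, and the region of Lemma~\ref{horn} contains $Q_2\times(-1,-\sigma_0)$. Put
\[
\sigma_j=2^{-j}\sigma_0,\qquad h_0=2,\qquad h_{j+1}=h_j-4\sigma_j^a>\tfrac32 .
\]
We prove by induction that the flow consists of $m$ sheets in $Q_{h_j}\times(-1,-\sigma_j)$, with slopes at most $\frac1{50}+\sum_{k<j}\sigma_k^a\le\frac1{10}$. Assume this for $j$, and write $\sigma=\sigma_j$ and $h=h_j$.

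By (F3), each $w(\cdot,-2\sigma)$ extends to a bounded holomorphic function on the rhombus $\{|\mathrm{Im}\,z|<c(h-|\mathrm{Re}\,z|)\}$. Consider the harmonic measure of the slit $[-\sqrt\sigma,\sqrt\sigma]$ in this rhombus. It is at least $c/|\log\sigma|$ on $[-h/2,h/2]$. By a Harnack chain of $O(a|\log\sigma|)$ discs, it is at least $c\,\sigma^{Ca}/|\log\sigma|$ at all real points with $|x_1|\le h-\sigma^a$. We fix $a$ with $Ca<b/2$. The two constants theorem and~\eqref{tiny} then give
\[
|w(x_1,-2\sigma)|\le\sigma^{10}\qquad\text{for }|x_1|\le h-\sigma^a .
\]

Extend $u_1(\cdot,-2\sigma)$ from this interval to $\R$ by cutting off its derivative in a layer of width $\sigma^a/2$. By (F3) the $p$-th derivative of the extension is $O(\sigma^{-a(p-1)})$. Let $U$ be the solution of~\eqref{graph} with this datum at time $-2\sigma$. By scaling, it exists with the same bounds for a time $c\sigma^{2a}>4\sigma$. On $[-2\sigma,2\sigma]$ we have $|U_t|+|U_{xx}|\le C\sigma^{-a}$, and $U_x$ changes by at most $C\sigma^{1-2a}$. Lemma~\ref{barrier} gives
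\begin{equation}\label{thin}
|x'-U|\le\sigma^9\qquad\text{on }\MM\cap\big(Q_{h-2\sigma^a}\times(-2\sigma,2\sigma)\big).
\end{equation}

Apply Lemma~\ref{tube} with $\rho=\sigma$ and $I=(-2\sigma,-\sigma/4)$. The number of graphs is $m$, as one sees near $x_1=0$ from Lemma~\ref{horn}. So there are $m$ sheets in $Q_{h-3\sigma^a}\times(-3\sigma/2,-\sigma/3)$. By interpolation between~\eqref{thin} and (F3), their slopes differ from $U_x$ by at most $\sigma$ in $Q_{h-4\sigma^a}\times[-\sigma,-\sigma/2]$. This completes the induction.

Thus~\eqref{thin} holds for every $j$, in cubes containing $Q_1$. Suppose that the time $0$ is not atomic, and apply Lemma~\ref{tube} with $\rho=\sigma_j$ and $I=(-2\sigma_j,2\sigma_j)$. If there are $m'$ graphs at a good time $t$, then
\[
\mu_t(\zeta)=\frac{m'}m\,\mu_{-2\sigma_j}(\zeta)+o(1)\qquad\text{as }j\to\infty .
\]
Since $\mu_t(\zeta)$ is continuous and positive at $t=0$, we have $m'=m$ for large $j$. By Lemma~\ref{tube}(ii) the point $X$ is regular, a contradiction.
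\end{proof}

\begin{proof}[Proof of Proposition~\ref{countable}]
Suppose the contrary. Then there is an uncountable set $\Sigma$ of singular points with distinct non-atomic times. An uncountable subset of a Euclidean space is not discrete. Applying this to the pairs $(X,\Theta(X))$, we see that every uncountable subset of $\Sigma$ contains points $X_j\ne X$ with $X_j\to X$ and $\Theta(X_j)\to\Theta(X)$. By Lemma~\ref{decay}, only countably many points of $\Sigma$ lie over $P$, and only countably many others fail to satisfy $T(X,r)=O(r^{3/2})$.

So Lemma~\ref{horn} applies at uncountably many points of $\Sigma$. We choose the coordinate axes from a countable dense family and $\sigma_*$ rational. Then it applies at uncountably many of them with the same $m$, the same axes and the same $\sigma_*$. Among these take $X_j\to X=(0,0)$ with $X_j\ne X$. With $r_j=|x_j|$ we have $t_j=o(r_j^2)$. As $X_j\in\MM$, the first coordinate $\xi_j$ of $x_j$ satisfies $|\xi_j|\ge r_j/2$.

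By Lemma~\ref{flat}, the difference $w$ of two sheets at $X$ has a non-zero Taylor series. Let $H$ be its lowest homogeneous part, of degree $d$, where $t$ has weight two. The function $w$ solves a linear system $w_t=aw_{xx}+Bw_x$ with scalar $a>0$ and with coefficients smooth up to $X$. So $H_t=a(0,0)H_{xx}$, and therefore $H(x_1,0)=v\,x_1^d$ with $v\ne0$. It follows that $|H(\xi_j,t_j)|\ge c\,r_j^d$.

Over the rectangle $\{|x_1|\le r_j,\ -2r_j^2\le t\le-r_j^2\}$ the sheets at $X_j$ are the same as those at $X$. Let $w_j$ be the difference of sheets at $X_j$ which equals $w$ there, and let $H_j$ be its Taylor polynomial at $X_j$ of weighted degree $d$. The bounds~\eqref{gevrey} are uniform in $j$, so $H-H_j=O(r_j^{d+1})$ on the rectangle. Since $H-H_j$ is a polynomial of bounded degree, the same holds at $(\xi_j,t_j)$. But all sheets at $X_j$ pass through $X_j$, so $H_j(\xi_j,t_j)=0$. Hence $H(\xi_j,t_j)=O(r_j^{d+1})$, a contradiction.
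\end{proof}

\subsection{Proof of the existence theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
Take the limit flow of Section~\ref{sec:limit}, without splittings. Let $S$ be the union of $\EE$ and of the times of singular points. It is closed, because the flows stay in a compact set, and it is countable by Proposition~\ref{countable}.

On a compact interval disjoint from $S$ there are no moves for large $i$, and $\int|\kk^i|^2\dd s$ is uniformly bounded. By Lemma~\ref{local}, so is $\int\sup|\kk^i|^2\dd t$. For the constant speed parametrisations we have
\[
|\gamma^i_t|\le C\Big(\sup|\kk^i|+\int|\kk^i|^2\dd s\Big),
\]
and the unit tangents satisfy $\int_0^1|\tau^i_x|^2\dd x=L\int|\kk^i|^2\dd s$ on an edge of length $L$. So along one subsequence the graphs are fixed on each component of $[0,\infty)\setminus S$, and the $\gamma^i$ converge there locally uniformly with values in $C^1$. The limit is a solution with length measures $\mu_t$.

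For $t\in S\setminus\{0\}$ let $\NN_t$ be a subsequential uniform limit of the approximating networks, parametrised with constant speed. Connectedness passes to the limit, (b) follows from lower semicontinuity of length and~\eqref{limit}, and (c) follows from~\eqref{cycles}. The number of edges and the homotopy type change only through reductions.

Finally, let $\NN_0$ be admissible for~\cite{GMP}, with maximal time $T_{\max}$. We let the $i$-th flow be the classical solution up to a time $T_i\uparrow T_{\max}$ and perform the first surgery at $T_i$. All the estimates above remain valid, and the limit extends the maximal solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{regular}]
Near a time outside $S$ at which all edges have positive length, the approximating flows are close at small scales to static lines, half-lines or regular triods. By (F2) the limit is a smooth solution there.

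Suppose that constant edges occur at times outside $S$, and let $t'$ be the infimum of these times. Choose such times $t'_j\to t'$, and indices $i_j\to\infty$ for which the $i_j$-th flow has an edge shorter than $1/j$ at time $t'_j$. Interrupt this flow at $t'_j$ by applying (R2) or (R3) to that edge, and continue it as in Section~\ref{sec:limit}. The new limit agrees with the old one before $t'$, and $t'$ belongs to the new set $\EE$. Connectedness was not used in Sections~\ref{sec:eps} and~\ref{sec:count}, so the new set of singular times is again closed and countable.

Repeat this procedure for the times after $t'$. Each repetition keeps the earlier splitting interruptions and lowers the number of edges, so the process stops after at most $N$ steps. The final flow has no constant edges outside $S$.
\end{proof}

\section{Long Time Behaviour of the Flow}\label{sec:long}

\begin{proof}[Proof of Theorem~\ref{longtime}]
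Since $\iint|\kk|^2\dd\mu_t\dd t\le L_0$, there are times $t_j\to\infty$ outside $S$ at which $\int|\kk|^2\dd s\to0$. A subsequence of $\NN_{t_j}$ converges to a degenerate regular network with straight edges.

Suppose that $\NN_0$ has no loops. Then no approximating network has loops. Hence the constants $\Lambda$, $r_0$ and $\eps_0$ of Section~\ref{sec:eps} can be chosen to be the same for all intervals after the time $1+\max\EE$. As $D$ is finite, $D(\R^n\times[t,\infty))\to0$ as $t\to\infty$. Theorem~\ref{epsreg}, with $r=r_0/4$, shows that $S$ is bounded and that $\int|\kk|^2\dd s\to0$ as $t\to\infty$. In particular the graph is eventually a fixed forest $G$, and every sequence of times tending to infinity has a subsequence along which the networks converge in $C^1$.

Let $(G,\gamma)$ be such a limit, and let $\tau_e$ be the constant unit tangents of its edges. For any network $(G,\tilde\gamma)$ with the same endpoints, the angle condition gives
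\[
\mathrm{length}(\tilde\gamma)\ge\sum_e\int_e\tau_e\cdot\mathrm d\tilde\gamma=\sum_e\int_e\tau_e\cdot\mathrm d\gamma=\mathrm{length}(\gamma).
\]
If equality holds, each edge of $\tilde\gamma$ is a segment in the direction $\tau_e$, possibly of length zero. Starting from the endpoints, the junctions are then determined one after the other as intersections of two non-parallel lines. Thus $\gamma$ is the unique shortest network with this graph and these endpoints. All subsequential limits therefore coincide, and the flow converges.
\end{proof}

\end{document}
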